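# Hermitian-symplectic manifolds are balanced

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact complex manifold whose complex structure is tamed by a symplectic form carries a balanced metric. The result holds in every dimension and needs no further hypothesis. It shows that the Streets–Tian conjecture follows from the Fino–Vezzoni conjecture. We deduce it from a regularization theorem: a compact complex manifold is balanced as soon as it carries a closed current of bidimension $(1,1)$ which dominates a strictly positive form. The main step is a substitute for the theorems of Siu and Skoda–El Mir, valid for $\partial\bar\partial$-closed currents. We give applications to meromorphic images of balanced manifolds and to the moduli spaces of the Kobayashi–Hitchin correspondence.

## 0 Introduction

Let $X$ be a compact connected complex manifold of dimension $n\ge 2$. This article compares three weakenings of the Kähler condition for a Hermitian form $\omega$ on $X$. All three occur in the gauge theory of holomorphic bundles.

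**Balanced metrics.** The form $\omega$ is *balanced*, or semi-Kähler, if $d\omega^{n-1}=0$. For such a metric the degree of a holomorphic bundle is a topological invariant. Lübke and Teleman [LT] constructed a canonical Hermitian metric on the smooth part of the moduli spaces of stable oriented pairs. They proved that it is Kähler when the base metric is balanced.

**Pluriclosed metrics.** The form $\omega$ is *pluriclosed* if $\partial\bar\partial\omega=0$. Over an arbitrary Gauduchon base, the canonical metric of [LT] is pluriclosed. Lübke and Teleman expected this condition to be very restrictive in dimension at least three. A precise statement of this kind was later conjectured by Fino and Vezzoni [FV]: *a compact manifold with a pluriclosed metric and a balanced metric is Kähler.*

**Hermitian-symplectic metrics.** The form $\omega$ is *Hermitian-symplectic* if it is the $(1,1)$-component of a closed real $2$-form $\Omega$. Equivalently, $\Omega$ is a symplectic form which tames the complex structure. Such a metric is pluriclosed. The Streets–Tian conjecture ([ST]; see also [LZ]) states that *a compact Hermitian-symplectic manifold is Kähler.* By Sullivan's theorem [Su], this amounts to a question going back to Harvey and Lawson [HL]: does every non-Kähler compact manifold carry a non-zero positive exact current of bidimension $(1,1)$?

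Our main result is the following.

**Theorem A.** *Every compact Hermitian-symplectic manifold admits a balanced metric.*

We do not prove that the manifold is Kähler. Theorem A reduces the Streets–Tian conjecture to the Fino–Vezzoni conjecture in each dimension. It also answers the question of Harvey and Lawson for all manifolds which are not balanced.

Theorem A follows from a general existence criterion.

**Theorem B.** *Let $(X,\omega)$ be a compact Hermitian manifold. The following conditions are equivalent.*

1. *$X$ admits a balanced metric.*
2. *There is a closed real $(n-1,n-1)$-current $\Psi$ with $\Psi\ge\omega^{n-1}$.*
3. *The integrals $\int_X\omega'\wedge\omega^{n-1}$ are bounded when $\omega'$ runs over the Hermitian forms $\omega+(d\gamma)^{1,1}$, with $\gamma$ a smooth real $1$-form.*

No assumption is made on the singularities of $\Psi$. The analogous statement for Kähler metrics is false, since non-projective Moishezon manifolds carry Kähler currents.

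**Previous results.** The Streets–Tian conjecture is known for surfaces [LZ], [ST]. In higher dimensions it has been proved for various special classes: nilmanifolds [EFV], twistor spaces [Ve], Fujiki's class $\mathcal C$ [Ch] and, recently, compact homogeneous quotients [CC]. For arbitrary Hermitian-symplectic manifolds, the closest result we know is that they are *strongly Gauduchon* [YZZ], [DP]. This means that some $\omega^{n-1}$ is the $(n-1,n-1)$-component of a closed real form, a condition weaker than being balanced.

Dinew and Popovici [DP] introduced the study of the volume on the Aeppli class of a Hermitian-symplectic metric, and the volume bound in section 4.1 is theirs. Kwong [Kw] and Cao–Chen [CC] use the boundedness of the set of *invariant* metrics in an Aeppli class. In their setting this set is finite dimensional and no regularity problem arises.

The closest predecessor of Theorem B is the theorem of Alessandrini and Bassanelli that balancedness is a bimeromorphic invariant [AB1], [AB2]. The currents which occur there are smooth outside an analytic set.

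The difficulty in the general case is the following. By Michelsohn's criterion [Mi], the obstruction to a balanced metric is a positive current $S=(d\gamma)^{1,1}$. To show that $S=0$ one would like to intersect $S$ with $\Psi$. Smoothing $S$ destroys its positivity near the set $E_S$ where its Lelong numbers are positive, and $\Psi$ may have mass on $E_S$. If $S$ were closed, $E_S$ would be a countable union of analytic sets [Si], and the Skoda–El Mir theorem [Sk], [EM] would allow us to discard that part of $\Psi$. But $S$ is only $\partial\bar\partial$-closed, so Siu's theorem does not apply. We prove directly that $\mathbf 1_{E_S}\Psi$ is closed.

Our smoothing operator is a variant of Demailly's [De]. Treating the smoothing radius as an additional variable goes back to Kiselman [Ki]. The energy estimate of section 1.2 is in the spirit of Fornæss and Sibony [FS].

**The structure of the article.** Section 1 is local and contains the main estimate. Section 2 constructs the global regularization. In section 3 we prove an intersection theorem and deduce Theorem B. Section 4 contains the proof of Theorem A and the other applications. A kernel estimate is proved in the Appendix.

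**Notations and conventions.** We fix a Hermitian form $\omega$ on $X$ and write $d(x,y)$ and $B(x,r)$ for its distance and balls. In coordinates, repeated indices are summed. A real $(1,1)$-form or current $S=iS_{j\bar k}\,dz_j\wedge d\bar z_k$ is identified with the Hermitian form $S(\xi,\bar\eta)=S_{j\bar k}\xi_j\bar\eta_k$.

A current $S$ is *pluriclosed* if $\partial\bar\partial S=0$. If $S$ is positive, $\|S\|$ denotes its trace measure, and
$$E_S:=\Big\{x\ \Big|\ \limsup_{r\to0}\ r^{2-2n}\|S\|(B(x,r))>0\Big\}.$$
This set does not depend on the metric. It has Lebesgue measure zero, because $r^{-2n}\|S\|(B(x,r))$ has a finite limit almost everywhere.

Aeppli and Bott–Chern cohomology can be computed with forms or with currents [Sc]. Hence a real pluriclosed $(1,1)$-current on $X$ can be written as
$$S=S_0+\beta^{1,1},\tag{1}$$
where $S_0$ is a smooth real pluriclosed form and $\beta$ is an exact real current of degree $2$. For a closed real $(n-1,n-1)$-current $\Psi$ we put $\{S\}\cdot\{\Psi\}:=\int_XS_0\wedge\Psi$. This is the usual pairing of the two cohomology classes.

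## 1 Pluriclosed currents in a coordinate ball

In this section $S$ is a positive pluriclosed $(1,1)$-current on a ball $B\subset\mathbb C^n$. The equation $\partial\bar\partial S=0$ reads
$$\partial_l\partial_{\bar m}S_{j\bar k}+\partial_j\partial_{\bar k}S_{l\bar m}=\partial_j\partial_{\bar m}S_{l\bar k}+\partial_l\partial_{\bar k}S_{j\bar m}.\tag{2}$$

### 1.1 Averages at scale $r$

Choose a smooth function $\varrho$ on $[0,\infty)$ which is positive on $[0,1)$, vanishes on $[1,\infty)$ and satisfies $\int_{\mathbb C^n}\varrho(|w|^2)\,dw=1$. Put
$$\sigma(t)=\int_t^\infty\varrho,\qquad \tau(t)=\int_t^\infty\sigma .$$
Below, $\varrho,\sigma,\tau$ are evaluated at $|w|^2$, and $S$ and its derivatives are evaluated at $z+rw$. The integrals over $w$ are therefore convolutions with test functions. For $r=e^s<\operatorname{dist}(z,\partial B)$ we define smooth functions of $(z,s)$:
$$h_{j\bar k}=\frac14\int S_{j\bar k}\,\varrho\,dw,\qquad \alpha_j=\frac r2\int S_{j\bar m}\bar w_m\,\varrho\,dw,$$
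$$b=r^2\int S_{l\bar m}w_l\bar w_m\,\varrho\,dw,\qquad \nu=\frac{r^2}2\int S_{l\bar l}\,\sigma\,dw .$$

**Lemma 1.1.** *One has $\nu\ge0$, $b\ge0$, $h\ge0$ and*
$$|\alpha_j\xi_j|^2\le b\,h(\xi,\bar\xi)\quad\text{for all }\xi\in\mathbb C^n,\tag{3}$$
$$\partial_sh_{j\bar k}=\partial_j\bar\alpha_k+\partial_{\bar k}\alpha_j-\partial_j\partial_{\bar k}\nu,\tag{4}$$
$$\partial_s\nu=b.\tag{5}$$

**Proof:** The signs follow from $S\ge0$, and (3) is the Cauchy–Schwarz inequality for $S$.

Write $M(u)=\frac{r^2}2\int u(z+rw)\,\sigma\,dw$, so that $\nu=M(S_{l\bar l})$. We have $\bar w_m\varrho=-\partial\sigma/\partial w_m$ and $w_m\varrho=-\partial\sigma/\partial\bar w_m$. Integration by parts gives
$$\alpha_j=M(\partial_lS_{j\bar l}),$$
$$\partial_sh_{j\bar k}=\frac r4\int(w_l\partial_lS_{j\bar k}+\bar w_l\partial_{\bar l}S_{j\bar k})\,\varrho\,dw=M(\partial_l\partial_{\bar l}S_{j\bar k}).$$
So (4) is obtained by putting $m=l$ in (2), summing, and applying $M$.

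The same integration by parts, with $(\sigma,\tau)$ in place of $(\varrho,\sigma)$, gives
$$\partial_s\nu=2\nu+r^4\int\partial_l\partial_{\bar l}S_{j\bar j}\ \tau\,dw .$$
On the other hand $w_l\bar w_m\varrho=\delta_{lm}\sigma+\partial^2\tau/\partial w_m\partial\bar w_l$, so
$$b=2\nu+r^4\int\partial_m\partial_{\bar l}S_{l\bar m}\ \tau\,dw .$$
The double trace of (2) is $\partial_l\partial_{\bar l}S_{j\bar j}=\partial_m\partial_{\bar l}S_{l\bar m}$. This proves (5). ∎

By (5), $\nu(z,s)$ decreases as $s\to-\infty$ to a limit $\nu_0(z)\ge0$. This is Skoda's monotonicity theorem [Sk]. With Euclidean balls and traces,
$$c\,r^{2-2n}\|S\|(B(z,r/2))\le\nu(z,s)\le C\,r^{2-2n}\|S\|(B(z,r)).$$
We conclude:

**Corollary 1.2.** *One has $E_S=\{\nu_0>0\}$; in particular $E_S$ is a Borel set. Moreover $\|S\|(B(z,r))\le Cr^{2n-2}$ for small $r$, locally uniformly in $z$.*

### 1.2 Restricting a closed current to $E_S$

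Let $\Psi$ be a closed positive $(n-1,n-1)$-current on $B$. We write
$$i\,dz_j\wedge d\bar z_k\wedge\Psi=\psi^{j\bar k}\mu ,$$
where $\mu$ is a positive Radon measure and $(\psi^{j\bar k})$ is a Borel field of non-negative Hermitian matrices of trace $1$. The condition $d\Psi=0$ is equivalent to
$$\int\partial_jf\ \psi^{j\bar k}\,d\mu=0\qquad\text{for all }f\in C_c^\infty(B,\mathbb C)\text{ and all }k.\tag{6}$$
For $(1,0)$-forms $p,q$ we put $\langle p,q\rangle=p_j\bar q_k\psi^{j\bar k}$ and $|p|^2=\langle p,p\rangle$. We also put $\hat h=h_{j\bar k}\psi^{j\bar k}$. Writing $\psi$ as a sum of non-negative matrices of rank one, we get from (3)
$$|\alpha|^2\le b\,\hat h.\tag{7}$$

**Proposition 1.3.** *Suppose that for every compact set $K\subset B$*
$$\limsup_{s\to-\infty}\int_K\hat h(\cdot,s)\,d\mu<\infty.\tag{8}$$
*Then the current $\mathbf 1_{E_S}\Psi$ is closed.*

**Proof:** Fix $\theta\in C_c^\infty(B,[0,1])$, with support $K$. Choose $s_0$ such that the averages are defined on $K$ for $s\le s_0$ and the integrals in (8) are bounded for $s\le s_0$. Let $0<\varepsilon\le\frac12$ and put
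$$\phi=\frac1{\nu+\varepsilon},\qquad e=\partial\nu-\alpha,\qquad I(s)=\int\theta^2\phi\,\hat h\,d\mu .$$
Here $\partial$ acts on the variable $z$. The constants $C$ below do not depend on $\varepsilon$, $s$ or $L$. We have $0\le I(s)\le C/\varepsilon$.

*Step 1. A differential inequality.* For a real test function $f$, formula (4), together with (6) and its conjugate, gives
$$\int f\,\partial_s\hat h\,d\mu=\operatorname{Re}\int\langle\partial f,\partial\nu-2\alpha\rangle\,d\mu .$$
We apply this to $f=\theta^2\phi$, for which $\partial f=2\theta\phi\,\partial\theta-\theta^2\phi^2\partial\nu$. By (5), $\partial_s\phi=-\phi^2b$. Therefore
$$I'(s)=-\int\theta^2\phi^2\Big(b\hat h+|\partial\nu|^2-2\operatorname{Re}\langle\partial\nu,\alpha\rangle\Big)d\mu+2\operatorname{Re}\int\theta\phi\,\langle\partial\theta,e-\alpha\rangle\,d\mu .$$
The large bracket equals $|e|^2+(b\hat h-|\alpha|^2)$, so by (7) it is at least $|e|^2$. We also have
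$$2\theta\phi\,|\partial\theta|\,|e|\le\tfrac12\theta^2\phi^2|e|^2+2|\partial\theta|^2 .$$
It follows that
$$\frac12\int\theta^2\phi^2|e|^2d\mu\le-I'(s)+2\int|\partial\theta|^2d\mu+\frac C\varepsilon\int\theta|\alpha|\,d\mu.\tag{9}$$

*Step 2. Averaging over scales.* Let $J_L=[s_0-L,s_0]$. By (5), $\int_{J_L}b\,ds\le\nu(\cdot,s_0)\le C$ on $K$. Hence, by (7) and (8),
$$\int_{J_L}\!\int\theta|\alpha|\,d\mu\,ds\le\Big(\int_{J_L}\!\int_Kb\,d\mu\,ds\Big)^{\frac12}\Big(\int_{J_L}\!\int_K\hat h\,d\mu\,ds\Big)^{\frac12}\le C\sqrt L.\tag{10}$$
We integrate (9) over $J_L$, divide by $L$, and let $L\to\infty$ with $\varepsilon$ fixed. This gives
$$\limsup_{L\to\infty}\frac1L\int_{J_L}\!\int\theta^2\phi^2|e|^2\,d\mu\,ds\le4\int|\partial\theta|^2d\mu .$$
Now $|\partial\nu|\le|e|+|\alpha|$. The Cauchy–Schwarz inequality and (10) yield
$$\limsup_{L\to\infty}\frac1L\int_{J_L}\!\int\theta\,\frac{|\partial\nu|}{\nu+\varepsilon}\,d\mu\,ds\le C_1:=2\Big(\mu(K)\int|\partial\theta|^2d\mu\Big)^{\frac12}.\tag{11}$$
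The constant $C_1$ does not depend on $\varepsilon$.

*Step 3. Conclusion.* Let $f$ be a test function supported in $\{\theta=1\}$. We apply (6) to $f\log(1+\nu/\varepsilon)$. Since
$$|\partial_j\nu\,\psi^{j\bar k}|=|\langle\partial\nu,dz_k\rangle|\le|\partial\nu|,$$
we obtain, for every $s\le s_0$,
$$\Big|\int\log\Big(1+\frac\nu\varepsilon\Big)\partial_jf\,\psi^{j\bar k}d\mu\Big|\le\sup|f|\int\theta\,\frac{|\partial\nu|}{\nu+\varepsilon}\,d\mu .$$
As $s\to-\infty$, the left hand side converges, by dominated convergence, to the same expression with $\nu_0$ in place of $\nu$. Averaging over $J_L$ and using (11), we get
$$\Big|\int\log\Big(1+\frac{\nu_0}\varepsilon\Big)\partial_jf\,\psi^{j\bar k}d\mu\Big|\le C_1\sup|f| .$$
The functions $\log(1+\nu_0/\varepsilon)/\log(1/\varepsilon)$ are uniformly bounded on $K$. As $\varepsilon\to0$ they converge pointwise to $\mathbf 1_{\{\nu_0>0\}}=\mathbf 1_{E_S}$. Dividing by $\log(1/\varepsilon)$ and passing to the limit gives
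$$\int_{E_S}\partial_jf\,\psi^{j\bar k}d\mu=0 .$$
Since $\theta$ was arbitrary, this is (6) for the current $\mathbf 1_{E_S}\Psi$. ∎

**Remark 1.4.** Let $D$ be a smooth hypersurface and $u>0$ a pluriharmonic function. For $S=u[D]$, the function $\nu_0$ is a constant multiple of $u\mathbf 1_D$. Its upper level sets are in general not analytic, and restricting a closed current to them creates a boundary. For a current $\Psi$ supported in $D$, the estimate (11) plays the role of the gradient bound for $\log u$.

## 2 Regularization on a compact manifold

Let $S$ be a positive pluriclosed $(1,1)$-current on $X$, written as in (1). For $x\in X$ and $r>0$ put
$$\lambda(x,r)=r+r^2\int_X\frac{d\|S\|(y)}{(r+d(x,y))^{2n}} .$$

**Lemma 2.1.** *The function $\lambda$ is bounded on $X\times(0,1]$. For every $x\notin E_S$ one has $\lambda(x,r)\to0$ as $r\to0$.*

**Proof:** Put $m(x,t)=t^{2-2n}\|S\|(B(x,t))$. By Corollary 1.2 and compactness, $m$ is bounded on $X\times(0,\infty)$. By Fubini's theorem,
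$$\lambda(x,r)-r=2n\int_0^\infty m(x,ru)\,\frac{u^{2n-2}}{(1+u)^{2n+1}}\,du .$$
The weight is integrable. The first claim follows, and the second follows by dominated convergence. ∎

**Proposition 2.2.** *For small $r>0$ there are smooth semipositive $(1,1)$-forms $S_r$ and smooth exact real $2$-forms $\beta_r$ with the following properties.*

1. *$S_r\to S$ weakly as $r\to0$.*
2. *$-C\lambda(\cdot,r)\,\omega\le S_0+\beta_r^{1,1}-S_r\le C\lambda(\cdot,r)\,\omega$, with $C$ independent of $r$.*
3. *Let $K$ be a compact subset of a coordinate ball, and let $h$ be the average defined in section 1.1. There are constants $A$ and $C$ such that $h(\cdot,\log r)\le C(S_{Ar}+\omega)$ on $K$ for all small $r$.*

**Proof:**

*Step 1. The smoothing operator.* Let $\pi:TX\to X$ be the real tangent bundle. The Chern connection of $\omega$ splits the tangent bundle of $TX$ into a horizontal and a vertical part.

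Take the Mathai–Quillen Thom form of this metric connection [MQ] and pull it back by the fibrewise map $v\mapsto v/\sqrt{1-|v|^2}$. This map preserves the horizontal distribution. Extending by zero, we obtain a smooth closed $2n$-form $U$ supported in the closed unit disc bundle. It has the form
$$U=U_0+U_2+U_4+\cdots,$$
where $U_p$ has horizontal degree $p$. Only even degrees occur. The first term is $U_0=\chi(v)\,dv$, where $\chi$ is radial, positive for $|v|<1$, and of integral $1$ on each fibre. Let $U^r$ be the pull-back of $U$ by $v\mapsto v/r$, and let $\chi_r(v)=r^{-2n}\chi(v/r)$.

Let $\Phi(x,v)=\Phi_x(v)$ be the Riemannian exponential map. The map $(\pi,\Phi)$ identifies a small disc bundle with a neighbourhood of the diagonal in $X\times X$. Therefore, for small $r$, the operator
$$R_r\eta=\pi_*(\Phi^*\eta\wedge U^r)$$
has a smooth kernel and maps currents to smooth forms. It is real and commutes with $d$. We put $\beta_r=R_r\beta$. This is a smooth exact real form.

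For a complex tangent vector $\xi$ at $x$, let $\xi_v$ be the image under $d\Phi$ of its horizontal lift at $(x,v)$. Since $U$ has no component of horizontal degree $1$,
$$\beta_r(\xi,\eta)=\int_{T_xX}\beta(\xi_v,\eta_v)\,\chi_r(v)\,dv+\int_{T_xX}\Phi_x^*\beta\wedge U^r_2(\xi,\eta).\tag{12}$$
In the last integral $U_2^r(\xi,\eta)$ is a form of degree $2n-2$ on $T_xX$, obtained by dilating a fixed compactly supported form.

*Step 2. The types of the vectors $\xi_v$.* In holomorphic coordinates one has $\Phi_k=z_k+v_k+O(|v|^2)$. The horizontal lift of $\partial/\partial z_j$ for the Chern connection is
$$\frac\partial{\partial z_j}-\Gamma^k_{jl}\,v_l\,\frac\partial{\partial v_k}.$$
This vector field annihilates $\bar z_k+\bar v_k$, and it maps smooth functions which are $O(|v|^2)$ to functions which are $O(|v|^2)$.

Let $\xi$ be a unit vector of type $(1,0)$, and let $\xi_v=\xi_v'+\xi_v''$ be the decomposition into types $(1,0)$ and $(0,1)$. Then, in coordinates,
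$$\xi_v'=\xi+O(|v|),\qquad\xi''_v=O(|v|^2).\tag{13}$$
The vector $\xi'_v$ depends complex linearly on $\xi$. Hence
$$S_r(\xi,\bar\xi):=\int_{T_xX}S(\xi_v',\overline{\xi_v'})\,\chi_r(v)\,dv$$
defines a smooth semipositive $(1,1)$-form. The same formula applied to $S_0$ gives a form $(S_0)_r=S_0+O(r)$.

*Step 3. Proof of 2.* We take $\eta=\bar\xi$ in (12). The expression $\beta(\xi'_v,\overline{\xi'_v})$ involves only $\beta^{1,1}=S-S_0$. It contributes $S_r-(S_0)_r$ to $\beta_r^{1,1}$.

All the other terms are obtained by applying the coefficients of $\beta$ to test functions $k$ which are supported in $B(x,Cr)$ and satisfy
$$|\nabla^mk|\le Cr^{2-2n-m},\qquad m=0,1,2.\tag{14}$$
For the terms containing $\xi_v''$ or its conjugate, this follows from (13). For the last integral in (12), it follows by scaling. By Lemma 5.1 in the Appendix, all these terms are bounded by $C\lambda(x,r)$. This proves 2.

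*Step 4. Proof of 1.* By (13), we have in coordinates
$$(S_r)_{j\bar k}(x)=\int_{T_xX}S_{j\bar k}(\Phi(x,v))\,\chi_r(v)\,dv+O\big(r^{1-2n}\|S\|(B(x,Cr))\big).$$
The error term has local $L^1$-norm $O(r)$. The main term is the integral of the measure $S_{j\bar k}$ against a non-negative kernel $K_r(x,y)$. This kernel is supported in $|x-y|\le Cr$, and $\int K_r(x,y)\,dx\to1$ locally uniformly in $y$. So the main term converges weakly to $S_{j\bar k}$.

*Step 5. Proof of 3.* Choose $A$ such that, for $x\in K$ and small $r$, the Euclidean ball of radius $r$ around $x$ is contained in $\Phi_x(\{|v|\le Ar/2\})$. On this set $\chi_{Ar}\ge cr^{-2n}$, and the Jacobian of $\Phi_x$ is bounded above and below. By (13) and the positivity of $S$, on the same set
$$S(\xi,\bar\xi)\le2S(\xi'_v,\overline{\xi'_v})+Cr^2\|S\| .$$
We integrate this inequality against the convolution kernel which defines $h$. The result is
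$$h(\xi,\bar\xi)\le C\,S_{Ar}(\xi,\bar\xi)+Cr^{2-2n}\|S\|(B(x,Cr)).$$
The last term is bounded by Corollary 1.2. ∎

## 3 Balanced currents and balanced metrics

### 3.1 An intersection theorem

**Theorem 3.1.** *Let $S$ be a positive pluriclosed $(1,1)$-current and $\Psi$ a closed positive $(n-1,n-1)$-current on a compact complex manifold $X$.*

1. *The current $\Psi':=\mathbf 1_{X\setminus E_S}\Psi$ is closed.*
2. *If $\Psi\ge\Psi_0$ for a smooth semipositive form $\Psi_0$, then*
$$\{S\}\cdot\{\Psi'\}\ge\int_XS\wedge\Psi_0 .$$

**Proof:** Let $\Theta$ be any closed positive $(n-1,n-1)$-current. Since $\beta_r$ is smooth and exact, $\int\beta_r^{1,1}\wedge\Theta=0$. Statement 2 of Proposition 2.2 therefore gives
$$\Big|\int_XS_r\wedge\Theta-\{S\}\cdot\{\Theta\}\Big|\le C\int_X\lambda(\cdot,r)\,\omega\wedge\Theta.\tag{15}$$

First take $\Theta=\Psi$. Since $\lambda$ is bounded, the integrals $\int S_r\wedge\Psi$ are bounded. By statement 3 of Proposition 2.2, the hypothesis (8) holds in every coordinate ball. Proposition 1.3 now shows that $\mathbf 1_{E_S}\Psi$ is closed, and hence so is $\Psi'$.

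We may therefore take $\Theta=\Psi'$ in (15). This current has no mass on $E_S$. By Lemma 2.1 and dominated convergence, the right hand side of (15) tends to $0$. Since $E_S$ has Lebesgue measure zero,
$$\Psi'\ge\mathbf 1_{X\setminus E_S}\Psi_0=\Psi_0 .$$
Using $S_r\ge0$ and statement 1 of Proposition 2.2, we obtain
$$\{S\}\cdot\{\Psi'\}=\lim_{r\to0}\int_XS_r\wedge\Psi'\ge\lim_{r\to0}\int_XS_r\wedge\Psi_0=\int_XS\wedge\Psi_0 .\qquad∎$$

### 3.2 Proof of Theorem B

We use Michelsohn's criterion [Mi]: *a compact complex manifold is balanced if and only if every exact real current $\beta$ of degree $2$ with $\beta^{1,1}\ge0$ satisfies $\beta^{1,1}=0$.*

**1 ⇒ 3.** Let $\omega_1$ be a balanced metric. Then $\int\omega'\wedge\omega_1^{n-1}=\int\omega\wedge\omega_1^{n-1}$ for all the forms $\omega'$ in question. It remains to note that $\omega^{n-1}\le C\omega_1^{n-1}$.

**3 ⇒ 2.** Let $\mathcal E$ be the space of forms $(d\gamma)^{1,1}$ with $\gamma$ smooth and real. By assumption there is a constant $M\ge0$ such that $\int\eta\wedge\omega^{n-1}\le M$ for all $\eta\in\mathcal E$ with $\omega+\eta>0$. On the space of smooth real $(1,1)$-forms consider the sublinear functional
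$$p(\eta)=M\inf\{t>0\mid\eta<t\omega\}.$$
If $\eta\in\mathcal E$ and $\eta<t\omega$, then $\omega-\eta/t>0$. Hence
$$-\int\eta\wedge\omega^{n-1}\le p(\eta)\qquad\text{for all }\eta\in\mathcal E .$$
By the Hahn–Banach theorem, the left hand side extends to a linear functional $\Lambda\le p$ on all smooth real $(1,1)$-forms. Since $p$ vanishes on semi-negative forms, $\Lambda$ is a positive current. The current $\Psi=\omega^{n-1}+\Lambda$ annihilates $\mathcal E$, so it is closed.

**2 ⇒ 1.** Let $\beta$ be an exact real current with $S=\beta^{1,1}\ge0$. Then $S$ is pluriclosed, and we can take $S_0=0$ in (1). Theorem 3.1 with $\Psi_0=\omega^{n-1}$ gives
$$0=\{S\}\cdot\{\Psi'\}\ge\int_XS\wedge\omega^{n-1}.$$
Hence $S=0$, and $X$ is balanced. ∎

When $\Psi$ has integrable coefficients, we can also prescribe the cohomology class of the metric.

**Corollary 3.2.** *Let $\Psi\ge\omega^{n-1}$ be a closed $(n-1,n-1)$-current with $L^1$ coefficients. Then the Bott–Chern class of $\Psi$ contains $\omega_1^{n-1}$ for some balanced metric $\omega_1$.*

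**Proof:** Every strictly positive $(n-1,n-1)$-form is the $(n-1)$-th power of a Hermitian form [Mi]. Let $\Psi_1$ be a smooth real representative of the class. Suppose that no form $\Psi_1+i\partial\bar\partial\eta$ is strictly positive. The Hahn–Banach theorem then gives a non-zero positive pluriclosed $(1,1)$-current $S$ with
$$\{S\}\cdot\{\Psi\}=\int S\wedge\Psi_1\le0 .$$
But $\Psi$ has no mass on the Lebesgue null set $E_S$, so $\Psi'=\Psi$. This contradicts Theorem 3.1. ∎

## 4 Applications

### 4.1 Hermitian-symplectic manifolds

**Proposition 4.1.** *Let $\omega$ be a Hermitian form on $X$. If the volumes $\int_X\omega'^n$ of the Hermitian forms $\omega'=\omega+(d\gamma)^{1,1}$ are bounded, then $X$ is balanced.*

**Proof:** Let $V$ be a bound for these volumes. The form $\frac12(\omega+\omega')$ belongs to the same family, so
$$n\int_X\omega'\wedge\omega^{n-1}\le\int_X(\omega+\omega')^n\le2^nV .$$
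Thus condition 3 of Theorem B holds. ∎

**Proof** (of Theorem A): Let $\Omega$ be a closed real $2$-form with $\omega=\Omega^{1,1}>0$. Let $\gamma$ be a smooth real $1$-form such that $\omega'=\omega+(d\gamma)^{1,1}>0$. Write $\Omega+d\gamma=\rho+\omega'+\bar\rho$, with $\rho$ of type $(2,0)$. Then
$$(\Omega+d\gamma)^n=\sum_{0\le2k\le n}\frac{n!}{k!\,k!\,(n-2k)!}\ \rho^k\wedge\bar\rho^k\wedge\omega'^{\,n-2k}.$$
Every term is non-negative, because $\rho^k$ has type $(2k,0)$. By Stokes' theorem,
$$\int_X\omega'^n\le\int_X(\Omega+d\gamma)^n=\int_X\Omega^n .$$
Proposition 4.1 applies. ∎

**Corollary 4.2.**

1. *Every counterexample to the Streets–Tian conjecture is a counterexample to the Fino–Vezzoni conjecture.*
2. *A compact complex manifold which is not balanced carries a non-zero positive $d$-exact current of bidimension $(1,1)$.*
3. *A compact pluriclosed manifold which satisfies the $\partial\bar\partial$-lemma is balanced.*

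**Proof:** The first statement is clear, since a Hermitian-symplectic metric is pluriclosed.

By [Su], a compact complex manifold without a non-zero positive exact current of bidimension $(1,1)$ is Hermitian-symplectic. This gives the second statement.

For the third, let $\omega$ be pluriclosed. The form $\partial\omega$ is closed and $\partial$-exact, so $\partial\omega=\partial\bar\partial u$ for a $(1,0)$-form $u$. Then $\omega+\partial u+\bar\partial\bar u$ is closed, and Theorem A applies. ∎

### 4.2 Images of balanced manifolds

Michelsohn [Mi] proved that balancedness descends under submersions. Alessandrini and Bassanelli [AB2] proved that it descends under modifications. Theorem B removes all conditions on the map.

**Theorem 4.3.** *Let $f:Y\dashrightarrow X$ be a dominant meromorphic map between compact connected complex manifolds. If $Y$ is balanced, then so is $X$.*

**Proof:** Blow-ups of balanced manifolds along smooth centres are balanced [AB1]. By Hironaka's theorem we may therefore assume that $f$ is holomorphic and surjective.

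Let $\omega_Y$ be a balanced metric on $Y$, scaled so that $\omega_Y\ge f^*\omega$, and let $m=\dim Y$. The current $\Psi=f_*(\omega_Y^{m-1})$ is closed. For every semipositive $(1,1)$-form $\eta$ on $X$,
$$\int_X\eta\wedge\Psi\ge\int_Yf^*(\eta\wedge\omega^{n-1})\wedge\omega_Y^{m-n}=\int_{x\in X}\Big(\int_{f^{-1}(x)}\omega_Y^{m-n}\Big)\,\eta\wedge\omega^{n-1}.$$
The last integral is taken over the regular values of $f$. By Lelong's lower bound for the volume of an analytic set, the volumes of the smooth fibres are at least some constant $c>0$. Hence $\Psi\ge c\,\omega^{n-1}$, and Theorem B applies. ∎

### 4.3 Moduli spaces of oriented pairs

We recall the result of [LT, §5.1.3 and §5.2.2]. Let $g$ be a Gauduchon metric on $X$. Let $\mathcal M$ be the smooth part of a moduli space of $g$-stable oriented bundles or oriented pairs, under the hypotheses of those sections. Let $p:\mathcal M\times X\to\mathcal M$ be the projection. The form of the canonical Hermitian metric of $\mathcal M$ is
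$$\Omega_{\mathcal M}=p_*(Q\wedge\omega_g^{n-1})+\Omega'.\tag{16}$$
Here $Q$ is a closed real $(2,2)$-form on $\mathcal M\times X$, namely a characteristic form of the universal connection, and $\Omega'$ is a closed real $(1,1)$-form on $\mathcal M$. In particular $\Omega_{\mathcal M}$ is Kähler when $g$ is balanced.

**Theorem 4.4.**

1. *Suppose that $X$ is Hermitian-symplectic, or more generally that it carries a current as in Theorem B. Then $X$ has a Hermitian metric for which the degree is a topological invariant and all the moduli spaces $\mathcal M$ are Kähler.*
2. *Suppose that $g$ is strongly Gauduchon. Then every compact complex submanifold $Y\subset\mathcal M$ admits both a pluriclosed metric and a balanced metric.*

**Proof:** For the first statement, take the balanced metric given by Theorem A or Theorem B and use (16).

For the second, let $\Gamma$ be a closed real form on $X$ whose $(n-1,n-1)$-component is $\omega_g^{n-1}$. Its other components have types $(n,n-2)$ and $(n-2,n)$. The real $2$-form $p_*(Q\wedge\Gamma)+\Omega'$ is closed. Fibre integration lowers the type by $(n,n)$, so the $(1,1)$-component of this form is $\Omega_{\mathcal M}$. Its restriction shows that $Y$ is Hermitian-symplectic, and in particular pluriclosed. By Theorem A, $Y$ is balanced. (If $\dim Y\le1$ there is nothing to prove.) ∎

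## 5 Appendix

We prove the estimate used in section 2. The $(2,0)$-component of $\beta$ need not have measure coefficients, but at every scale it is controlled by $S$.

**Lemma 5.1.** *Let $S=S_0+\beta^{1,1}$ be as in section 2, and let $K$ be a compact subset of a coordinate ball. Let $x\in K$, let $r$ be small, and let $k$ be a test function supported in $B(x,Cr)$ which satisfies (14). Then every coefficient $u$ of $\beta$ satisfies*
$$|\langle u,k\rangle|\le C'\lambda(x,r),$$
*where $C'$ does not depend on $x$, $r$ or $k$.*

**Proof:** Note that $\|k\|_{L^1}\le Cr^2$. So a distribution which is smooth near $K$ contributes $O(r^2)$. The coefficients of $S$ contribute at most
$$Cr^{2-2n}\|S\|(B(x,Cr))\le C\lambda(x,r).$$
This proves the claim for $\beta^{1,1}$. Since $\beta$ is real, it remains to treat a coefficient $u$ of $\rho=\beta^{2,0}$.

The $(2,1)$-component of the equation $d\beta=0$ is $\bar\partial\rho=-\partial(S-S_0)$. Hence each derivative $\partial_{\bar l}u$ is a linear combination of first derivatives of the coefficients of $S-S_0$. Applying $\partial_l$ and summing, we obtain for the Euclidean Laplacian
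$$\Delta u=\sum_{j,m}D^{j\bar m}S_{j\bar m}+(\text{a smooth function}),$$
where the $D^{j\bar m}$ are homogeneous second order operators with constant coefficients.

Let $N$ be the Newton kernel of $\mathbb R^{2n}$, and let $\theta$ be a cut-off function in the coordinate ball which equals $1$ near $K$. By elliptic regularity,
$$u-\sum_{j,m} D^{j\bar m}N*(\theta S_{j\bar m})$$
is smooth near $K$. Therefore
$$|\langle u,k\rangle|\le Cr^2+C\int\theta(y)\,|\nabla^2(N*k)(y)|\,d\|S\|(y).$$

Suppose that $k$ is supported in the Euclidean ball of radius $C_0r$ around $x$. For $|y-x|\ge2C_0r$ we differentiate $N$ and get
$$|\nabla^2(N*k)(y)|\le C\|k\|_{L^1}|y-x|^{-2n}\le Cr^2|y-x|^{-2n}.$$
For $|y-x|\le2C_0r$ we differentiate $k$ and get
$$|\nabla^2(N*k)(y)|\le Cr^{-2n}\int_{|w|\le3C_0r}|N(w)|\,dw\le Cr^{2-2n}.$$
In both cases $|\nabla^2(N*k)(y)|\le Cr^2(r+|x-y|)^{-2n}$. The claim follows from the definition of $\lambda$. ∎
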